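\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\SU}{\on{SU}}
\newcommand{\SO}{\on{SO}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Compact character varieties via Ginzburg-Weinstein twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

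\begin{abstract}
Goldman conjectured that the mapping class group of a surface acts ergodically on its relative character varieties, for any compact Lie group. In genus zero, this was known for groups built from $\SU(2)$ and $\on{U}(1)$. Genus zero is also the setting in which Deroin-Tholozan, Tholozan-Toulisse and Feng-Zhang found compact components for the classical non-compact Hermitian groups.

We construct compact components for every simple Lie group of Hermitian type, including the two exceptional ones, and show that they are symplectomorphic to reductions of products of adjoint orbits. The symplectomorphism is a non-compact relative of the Ginzburg-Weinstein map. We then prove ergodicity in genus zero for generic boundary classes, both on these components and for all compact simply connected groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

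A theorem of Goldman \cite{go:er} asserts that the mapping class group of a surface acts ergodically on its relative $\SU(2)$-character varieties, and Goldman conjectured the same for all compact Lie groups. Pickrell-Xia \cite{pi:er1,pi:er2} proved this in genus at least two, and for the one-holed torus with almost all boundary conditions (see also \cite{go:su3}). Their argument needs a handle. To our knowledge, the case of genus zero has remained open for the simple groups of rank $>1$.

Genus zero is special in a second way. Benedetto-Goldman \cite{be:to} and Deroin-Tholozan \cite{de:su} discovered compact components in relative $\on{PSL}(2,\R)$-character varieties of spheres with holes, and Maret \cite{ma:er} proved ergodicity on them. Using parabolic Higgs bundles, Tholozan-Toulisse \cite{th:co} found compact components for $\SU(p,q)$, $\Sp(2m,\R)$ and $\SO^*(2m)$, and Feng-Zhang \cite{fe:co} for $\SO_0(2,q)$; see also \cite{wu:mi}. These constructions leave out the Hermitian real forms of $E_6$ and $E_7$.

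In this paper we treat both questions by comparing products in the group with sums in the Lie algebra. For symplectic matrices the comparison is elementary to state. Let $J$ be the standard complex structure on $\R^{2m}$. If $A$ is real, symmetric and positive definite, then $JA$ has eigenvalues $\pm\sqrt{-1}\,d_1,\ldots,\pm\sqrt{-1}\,d_m$ with $d_i>0$. The $d_i$ are called the \emph{symplectic eigenvalues} of $A$.

\begin{theorem}\label{th:sp}
Let $\mathcal{P}$ be the set of $n$-tuples $(A_1,\ldots,A_n)$ of positive definite matrices whose sum has all symplectic eigenvalues less than $\pi$. There are smooth maps $S_i\colon\mathcal{P}\to\Sp(2m,\R)$ such that the matrices $B_i=S_i^TA_iS_i$ satisfy
\[ e^{JB_1}\cdots e^{JB_n}=e^{J(A_1+\cdots+A_n)}.\]
The map $A\mapsto B$ is a diffeomorphism from $\mathcal{P}$ onto the set of positive definite tuples for which none of the matrices
\[ e^{JB_1}\cdots e^{JB_{j-1}}e^{sJB_j},\qquad 1\le j\le n,\quad 0\le s\le1,\]
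has the eigenvalue $-1$.
\end{theorem}

\emph{Remark.} The unitary counterpart is Thompson's exponential formula \cite{th:ex}. The condition on $B$ describes Krein's central zone of stability \cite{kr:fo}. Within this zone, the eigenvalue problem for products therefore has the same answer as the problem for sums, which was solved by Paradan \cite{pa:ho}.
\medskip

\emph{Example.} Let $m=1$ and $n=2$, and write $d',d'',d$ for the symplectic eigenvalues of $A_1,A_2,A_1+A_2$. Their possible values are given by $d\ge d'+d''$. On the other side, $e^{JB_1}$, $e^{JB_2}$ and their product are rotations of the hyperbolic plane. The three centers span a triangle with angles $d',d'',\pi-d$, and the inequality says that the angle sum is at most $\pi$. The bound $d<\pi$ is sharp. Indeed, for $d=\pi$ the formula would give $e^{JB_2}=-e^{-JB_1}$, which is impossible if $d'+d''<\pi$.
\medskip

More generally, let $G$ be a connected, non-compact simple Lie group of Hermitian type, contained in a simply connected complexification $G_\C$. Let $K$ be a maximal compact subgroup and $\g=\fk\oplus\fp$ the Cartan decomposition. There is a central element $z\in\fk$ for which $\ad_z$ is a complex structure on $\fp$. Each $\xi\in\fk$ then defines a Hermitian operator $h(\xi)=-\sqrt{-1}\,\ad_\xi|_\fp$. Put
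\[ \W=\Ad_G\{\xi\in\fk|\ h(\xi)>0\},\qquad \fD=\Ad_G\{\xi\in\fk|\ 0<h(\xi)<2\pi\},\]
and $D=\exp(\fD)$. The \emph{broken path} of $X\in\W^n$ is the map $p_X\colon[0,n]\to G$ given by
\[ p_X(j-1+s)=e^{X_1}\cdots e^{X_{j-1}}e^{sX_j},\qquad 0\le s\le 1.\]
We call $X$, and also the tuple $(e^{X_1},\ldots,e^{X_n})\in G^n$, \emph{short} if $p_X(s)\in D$ for all $s>0$.

\begin{theorem}\label{th:lin}
Let $\cU_0^{(n)}=\{X\in\W^n|\ X_1+\cdots+X_n\in\fD\}$. There is a smooth $G$-equivariant map $\psi\colon\cU_0^{(n)}\to G^n$ such that $\gamma=\exp\circ\Ad_\psi$ is a diffeomorphism onto the set of short tuples in $G^n$. The tuple $g=\gamma(X)$ has the following properties:
\begin{enumerate}
\item[(a)] $g_1\cdots g_n=\exp(X_1+\cdots+X_n)$.
\item[(b)] For all $j$, the product $g_1\cdots g_j$ is conjugate to $\exp(X_1+\cdots+X_j)$.
\end{enumerate}
\end{theorem}

We now turn to character varieties. Let $\Sigma$ be a sphere with $n+1$ holes, and $\Gamma$ its pure mapping class group. Choose standard generators $c_1,\ldots,c_n$ of $\pi_1(\Sigma)$, so that representations of this group become tuples in $G^n$. Given conjugacy classes $\cC=(\cC_0,\ldots,\cC_n)$, put
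\[ R(\cC)=\{g\in\cC_1\times\cdots\times\cC_n|\ g_1\cdots g_n\in\cC_0\},\qquad M(\cC)=R(\cC)/G.\]
The smooth part of $M(\cC)$ carries the $\Gamma$-invariant Atiyah-Bott-Goldman symplectic form. The additive model, for adjoint orbits $\cO=(\cO_0,\ldots,\cO_n)$, is the symplectic quotient
\[ N(\cO)=\{X\in\cO_1\times\cdots\times\cO_n|\ X_1+\cdots+X_n\in\cO_0\}/G.\]

\begin{theorem}\label{th:compact}
Let $G$ be of Hermitian type and $n\ge2$. Let $\cO_i\subset\fD$ be adjoint orbits, $\cC_i=\exp(\cO_i)$, and let $M^s(\cC)\subset M(\cC)$ be the set of classes of short representations.
\begin{enumerate}
\item[(a)] The map $\gamma$ induces a homeomorphism $N(\cO)\to M^s(\cC)$, which is a symplectomorphism between the smooth parts.
\item[(b)] If $M^s(\cC)$ is non-empty, it is a compact connected component of $M(\cC)$.
\item[(c)] $M^s(\cC)$ is $\Gamma$-invariant, and short representations take every simple closed curve to an elliptic element.
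\item[(d)] The short representations form a non-empty open subset of $G^n$, and almost all of them have dense image.
\end{enumerate}
\end{theorem}

By Theorem \ref{th:lin}(b), this symplectomorphism intertwines the additive and the multiplicative bending flows. Our last result concerns the dynamics. Here compact groups are allowed as well.

\begin{theorem}\label{th:erg}
Let $n\ge3$, and let $G$ be either compact, connected and simply connected, or of Hermitian type as above. There is a non-zero polynomial $Q$ in the values of the fundamental characters on $\cC_0,\ldots,\cC_n$ with the following property. If $Q(\cC)\neq0$, then $\Gamma$ acts ergodically on $M(\cC)$ in the compact case, and on $M^s(\cC)$ in the Hermitian case.
\end{theorem}

This proves Goldman's conjecture in genus zero for an open dense set of boundary classes, of full measure. Some restriction on the classes is necessary (Section \ref{subsec:special}), and we do not determine the exact exceptional set.

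The method comes from the work of Alekseev-Meinrenken \cite{al:gw} on the Ginzburg-Weinstein theorem. They join a multiplicative structure to its additive model by a scaled family of gauge transformations, integrate the Moser vector field to a group-valued `twist', and arrange compatibility with the Thimm actions along a chain. For products, such flows appear in \cite{al:li} for compact groups, and in \cite{al:ka} near the origin of a quadratic Lie algebra. Jeffrey \cite{je:ex} compared $M(\cC)$ with $N(\cO)$ for compact groups and small classes, and Foth-Lamb \cite{fo:po} studied a Poisson Lie version for $\SU(1,1)$. In \cite{al:gw} the flows are complete because the orbits are compact. Our orbits are not, and positivity takes the place of compactness. For Theorem \ref{th:erg} we follow Goldman-Xia \cite{go:xi} in passing from Dehn twists to Hamiltonian flows. The new step is to use the additive limit to show that these flows act with open orbits.

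\section{Positive paths}\label{sec:pos}

In this section and the next, $G$ is of Hermitian type. We collect the estimates that will keep the Moser flow from escaping to infinity.

\subsection{The positive cone}
We use one result from the theory of invariant cones \cite{vi:in,pa:in}: \emph{the set $\W$ is an open convex cone, and its closure contains no line.} Fix a $K$-invariant Euclidean norm on $\g$, and write $X=X_\fk+X_\fp$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item[(a)] One has $\W\cap\fk=\{\xi|\ h(\xi)>0\}$, and $G\times_K(\W\cap\fk)\to\W$ is a diffeomorphism.
\item[(b)] Every element of $D$ has exactly one fixed point in $G/K$. The set $D$ is open, and $\exp\colon\fD\to D$ is a diffeomorphism.
\item[(c)] There is a constant $C$ such that $X_\fk\in\W$ and $|X|\le C\tr h(X_\fk)$ for all $X\in\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h(\xi)>0$, then $\ad_\xi$ is invertible on $\fp$. Hence the base point is the only zero of $\xi$ on $G/K$, and (a) follows.

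If $0<h(\xi)<2\pi$, then $\exp\xi$ has no fixed vector in $\fp$, so it fixes only the base point. Any $\xi'\in\fD$ with $\exp\xi'=\exp\xi$ therefore lies in $\fk$, and satisfies $h(\xi')=h(\xi)$. Since $h$ is injective, $\xi'=\xi$. The eigenvalues of $\ad_\xi$ on $\fk_\C$ are $\sqrt{-1}$ times differences of eigenvalues of $h(\xi)$. Thus all eigenvalues of $\ad_\xi$ have modulus less than $2\pi$, and $\exp$ is regular at $\xi$. This proves (b).

The element $\exp(\pi z)$ acts as the Cartan involution, so $X_\fk\in\W$ by convexity. Suppose $X\in\overline{\W}$ has $\tr h(X_\fk)=0$. Since $h(X_\fk)\ge0$, this gives $X\in\fp$. Then $-X\in\overline{\W}$, and hence $X=0$. The inequality follows by homogeneity.
\end{proof}

For $X\in\W$ conjugate to $\xi\in\fk$, let $m_-(X)$ and $m_+(X)$ be the smallest and largest eigenvalues of $h(\xi)$. The stabilizer of $X$ is conjugate to the centralizer of $\xi$ in $K$, so it is compact and connected. The orbit of $X$ is closed, since $X$ is semi-simple.

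\subsection{Estimates along positive paths}
A piecewise smooth path $p$ in $G$ is \emph{positive} if its velocity $\dot pp^{-1}$ lies in $\W$. By Lemma \ref{lem:cone}, any path in $D$ may be written
\[ p=c\,\exp(\xi)\,c^{-1},\qquad \xi\in\fD\cap\fk,\quad c^{-1}\dot c\in\fp,\]
where $c$ is a horizontal lift of the path of fixed points. Put
\[ \tau=\tr h(\xi),\qquad \delta=\min\big(m_-(\xi),\,2\pi-m_+(\xi)\big).\]

\begin{lemma}\label{lem:est}
Along a positive path in $D$, the functions $m_\pm(\xi)$ increase. Furthermore, for a constant $C$ depending only on $G$,
\[ |\Ad_{c^{-1}}(\dot pp^{-1})|\le C\dot\tau,\qquad \delta\,|c^{-1}\dot c|\le C\dot\tau.\]
\end{lemma}

\begin{proof}
Let $k=\exp\xi$ and $V=\Ad_{c^{-1}}(\dot pp^{-1})\in\W$. Differentiating $p=ckc^{-1}$ gives
\[ V_\fk=\dot kk^{-1},\qquad V_\fp=(1-\Ad_k)(c^{-1}\dot c).\]
On $\fp$ we have $\Ad_k=e^{\sqrt{-1}h(\xi)}$. By Duhamel's formula, $h(\dot\xi)$ and the positive operator $h(V_\fk)$ have the same compression to each eigenspace of $h(\xi)$. First order perturbation theory shows that $m_\pm(\xi)$ have positive one-sided derivatives. Moreover $\dot\tau=\tr h(V_\fk)$, so Lemma \ref{lem:cone}(c) gives the first inequality. The second follows because $|(1-\Ad_k)v|\ge\frac2\pi\delta|v|$ for $v\in\fp$.
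\end{proof}

Since $\tau$ is bounded on $D$, integration gives the following form of the global hyperbolicity of $D$. A closely related statement is due to Hedicke-Neeb \cite{he:el}.

\begin{lemma}\label{lem:hyp}
Let $B\subset D$ be compact and $\epsilon>0$. The positive paths in $D$ that meet $B$ and satisfy $\delta\ge\epsilon$ all lie in one compact subset of $D$. In particular, so do the positive paths in $D$ with both end points in $B$.
\end{lemma}

\subsection{Short tuples}
A positive path starting at $1$ will be called \emph{short} if it lies in $D$ at all later times.

\begin{lemma}\label{lem:fam}
Let $p_u\colon[0,a]\to G$ be a continuous family of positive paths starting at $1$, with $u$ in a compact space. Suppose that the velocities lie in a compact subset of $\W$, and that $p_u(a)\in D$ for all $u$. Then the set of $u$ for which $p_u$ is short is open and closed.
\end{lemma}

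\begin{proof}
Let $B\subset\W$ be a compact convex set containing the velocities. For small $s$ one has $\log p_u(s)\in sB+O(s^2)$, uniformly in $u$. Hence there is $\epsilon>0$, depending only on $B$, such that $p_u(s)\in D$ for $0<s\le\epsilon$. Thus $p_u$ is short if and only if $p_u([\epsilon,a])\subset D$. This condition is open. It is closed by Lemma \ref{lem:hyp}, because $p_u(\epsilon)$ and $p_u(a)$ range over a compact subset of $D$.
\end{proof}

Let $\cU^{(n)}\subset\W^n$ be the set of short tuples. It is open, by Lemma \ref{lem:fam}.

\begin{proposition}\label{prop:short}
\begin{enumerate}
\item[(a)] If $X\in\cU^{(n)}$, then $e^{s_1X_1}\cdots e^{s_nX_n}\in D$ for all non-zero $s\in[0,1]^n$. In particular, $X_i\in\fD$, and $tX\in\cU^{(n)}$ for $0<t\le1$.
\item[(b)] The short tuples in $G^n$ are preserved by the braid group, acting by the moves $(g_i,g_{i+1})\mapsto(g_{i+1},\,g_{i+1}^{-1}g_ig_{i+1})$.
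\end{enumerate}
\end{proposition}

\begin{proof}
(a) Consider the piecewise linear paths $s(\cdot)$ from $0$ to $(1,\ldots,1)$ with $\dot s_i\ge0$ and $\sum\dot s_i=1$. They form a convex set, and pass through every point of the cube. The corresponding paths $e^{s_1X_1}\cdots e^{s_nX_n}$ have a common end point, and their velocities lie in a compact subset of $\W$. One of them is $p_X$, so by Lemma \ref{lem:fam} all of them are short. If we had $m_+(X_i)\ge2\pi$, then $\exp(2\pi X_i/m_+(X_i))$ would be an element of $D$ with more than one fixed point. Hence $X_i\in\fD$.

(b) For $u\in[0,1]$, replace two consecutive legs $X,Y$ of the broken path by the three legs
\[ uY,\qquad \Ad_{\exp(-uY)}X,\qquad (1-u)Y,\]
traversed in times $u$, $1$ and $1-u$. The end point does not depend on $u$. For $u=0$ and $u=1$ we obtain the broken paths before and after the move. Now apply Lemma \ref{lem:fam}.
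\end{proof}

\section{Linearization}\label{sec:lin}

The main result of this section is Proposition \ref{prop:twist}, which constructs a twist for two factors. Theorems \ref{th:sp}, \ref{th:lin} and \ref{th:compact} are deduced from it.

\subsection{The gauge transformation}
Let $\la\cdot,\cdot\ra$ be minus the Killing form. Moment maps are normalized by $\iota(\xi)\omega=d\la m,\xi\ra$, where $\xi$ also denotes the generating vector field. We need three facts on quasi-Hamiltonian spaces from \cite{al:mo}. For their extension to non-compact groups, see \cite{al:pu}.
\begin{enumerate}
\item[(i)] There is an invariant analytic 2-form $\varpi$ on $\g$ such that $(\omega,m)\mapsto(\omega+m^*\varpi,\exp m)$ is a bijection between Hamiltonian structures with moment map in $\fD$ and quasi-Hamiltonian structures with moment map in $D$. It takes orbits to conjugacy classes.
\item[(ii)] The fusion of two quasi-Hamiltonian spaces is quasi-Hamiltonian. It has moment map $m_1m_2$ and 2-form $\omega_1+\omega_2+\frac12\la m_1^*\theta^L,m_2^*\theta^R\ra$, where $\theta^L,\theta^R$ are the Maurer-Cartan forms.
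\item[(iii)] The 2-form of the fusion product $\cC_1\times\cdots\times\cC_n$, pulled back to the level set of a point of $\cC_0$, descends to the symplectic form of $M(\cC)$.
\end{enumerate}

Write $\cU=\cU^{(2)}$ and $\cU_0=\cU_0^{(2)}$. On $\cU$, define $\Phi(X,Y)=\log(e^Xe^Y)\in\fD$ and
\begin{equation}\label{eq:sigma}
\sigma=X^*\varpi+Y^*\varpi+\tfrac12\la(e^X)^*\theta^L,(e^Y)^*\theta^R\ra-\Phi^*\varpi.
\end{equation}
Let $\Phi_0(X,Y)=X+Y$. The formulas of \cite{al:mo} for the differentials and contractions of the terms in \eqref{eq:sigma} give
\begin{equation}\label{eq:closed}
d\sigma=0,\qquad \iota(\xi)\sigma=d\la\Phi-\Phi_0,\xi\ra
\end{equation}
for the diagonal action. Let $\omega_0$ denote the Kirillov form on the products of two orbits. By (i) and (ii), $\omega_0+\sigma$ is symplectic on the intersection of $\cU$ with any such product.

Next we scale. Let $r_t$ be multiplication by $t$, and put
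\[ \tilde\cU=\{(t,X,Y)\in[0,1]\times\W^2|\ t=0\text{ or }(tX,tY)\in\cU\},\]
\[ \Phi_t=t^{-1}r_t^*\Phi,\qquad \sigma_t=t^{-1}r_t^*\sigma.\]
If $(X,Y)$ ranges over a compact subset of $\W^2$ and $t$ is small, then $(tX,tY)$ is short, by the first step in the proof of Lemma \ref{lem:fam}. Moreover, $\Phi(tX,tY)$ is then given by the Campbell-Hausdorff series. Hence $\tilde\cU$ is open in $[0,1]\times\W^2$, and $\Phi_t,\sigma_t$ extend smoothly to $t=0$, with values $\Phi_0$ and $0$. The form $\omega_t=\omega_0+\sigma_t$ is symplectic on products of orbits, with moment map $\Phi_t$.

Let $E$ be the Euler vector field. By Proposition \ref{prop:short}(a), the invariant 1-form
\[ \beta_t=\int_0^1\iota(E)\sigma_{st}\,ds\]
is defined on all of $\tilde\cU$. Since $L_E\sigma_t=\partial_t(t\sigma_t)$ and $L_E\Phi_t=\partial_t(t\Phi_t)$, Equation \eqref{eq:closed} gives
\begin{equation}\label{eq:beta}
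d\beta_t=\sigma_t,\qquad \iota(\xi)\beta_t=-\la\Phi_t-\Phi_0,\xi\ra.
\end{equation}

\subsection{Compactness of the level sets}

\begin{proposition}\label{prop:proper}
For any orbits $\cO_1,\cO_2\subset\W$ and any $\mu\in\fD$, the set
\[ \{(t,X,Y)\in\tilde\cU|\ X\in\cO_1,\ Y\in\cO_2,\ \Phi_t(X,Y)=\mu\}\]
is compact.
\end{proposition}

\begin{proof}
We may assume $\mu\in\fk$. All constants below depend only on $\cO_1$ and $\mu$. For $t=0$, Lemma \ref{lem:cone}(c) bounds $|X|+|Y|$ by $C\tr h(\mu)$.

For $t>0$, apply Lemma \ref{lem:est} to the path $p(s)=e^{tX}e^{stY}$, $s\in[0,1]$, with $c(1)=1$ and $\xi(1)=t\mu$. By monotonicity,
\[ t\,m_-(X)\le h(\xi(s))\le t\,m_+(\mu).\]
Hence $\delta\ge\epsilon t$, where $\epsilon=\min(m_-(X),2\pi-m_+(\mu))$. On the other hand, $\int_0^1\dot\tau\,ds\le t\tr h(\mu)$. The factors of $t$ cancel, and $c$ stays in a fixed compact subset of $G$.

It follows that $X=t^{-1}\Ad_{c(0)}\xi(0)$ is bounded. The velocity of $p$ is the constant $t\Ad_{\exp(tX)}Y$. Integrating the first inequality of Lemma \ref{lem:est}, we find that $Y$ is bounded as well.

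It remains to show that the set is closed. Let $(t,X,Y)$ be a limit point. Then $X\in\cO_1$ and $Y\in\cO_2$. If $t=0$, the limit lies in $\tilde\cU$ by definition. If $t>0$, then $e^{tX}e^{tY}=e^{t\mu}\in D$, and $(tX,tY)$ is short by Lemma \ref{lem:fam}. In both cases $\Phi_t(X,Y)=\mu$ by continuity.
\end{proof}

\subsection{The Moser flow}

\begin{proposition}\label{prop:twist}
There is a smooth $G$-equivariant map $\psi\colon\cU_0\to G\times G$ with the following properties.
\begin{enumerate}
\item[(a)] $F=\Ad_\psi$ is a diffeomorphism $\cU_0\to\cU$, and $\Phi\circ F=\Phi_0$.
\item[(b)] For any Hamiltonian $G\times G$-manifold $(N,\omega,m)$, the map $F_N(x)=\psi(m(x)).x$ is a diffeomorphism $m^{-1}(\cU_0)\to m^{-1}(\cU)$, and
\[ F_N^*(\omega+m^*\sigma)=\omega.\]
\end{enumerate}
\end{proposition}

\begin{proof}
A 1-form $b$ on $\g\oplus\g$ may be viewed as a function with values in $\g\oplus\g$. Through the action, it defines a vector field $\pi^\sharp b$ on $\g\oplus\g$ and a vector field $b_N$ on $N$. These are $m$-related, and $\iota(b_N)\omega=m^*b$.

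The bundle map $b\mapsto b+\iota(\pi^\sharp b)\sigma_t$ is invertible. Indeed, if $b$ is in its kernel, then $\pi^\sharp b$ is in the kernel of $\omega_t$, so $\pi^\sharp b=0$ and therefore $b=0$. Hence there is a unique smooth family of invariant 1-forms $b_t$ on $\tilde\cU$ with
\begin{equation}\label{eq:moser}
b_t+\iota(v_t)\sigma_t=-\dot\beta_t,\qquad v_t=\pi^\sharp b_t.
\end{equation}
The vector field $v_t$ is tangent to the products of orbits, where it satisfies $\iota(v_t)\omega_t=-\dot\beta_t$. Using \eqref{eq:beta},
\[ v_t\la\Phi_t,\xi\ra=\omega_t(\xi,v_t)=\iota(\xi)\dot\beta_t=-\la\dot\Phi_t,\xi\ra.\]
Thus $\Phi_t$ is constant along the trajectories of $\partial_t+v_t$. By Proposition \ref{prop:proper}, each trajectory with $\Phi_t\in\fD$ exists for all $t\in[0,1]$. This applies to the trajectories starting in $\cU_0$ at $t=0$, and to those ending in $\cU$ at $t=1$. The flow $F_t$ therefore gives a diffeomorphism $F=F_1\colon\cU_0\to\cU$ with $\Phi\circ F=\Phi_0$.

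Integrating the $\g\oplus\g$-valued function $b_t\circ F_t$ in the group $G\times G$, we obtain smooth equivariant maps $\psi_t\colon\cU_0\to G\times G$ with $\psi_0=1$ and $F_t=\Ad_{\psi_t}$. Put $\psi=\psi_1$. The flow of $(b_t)_N$ is $x\mapsto\psi_t(m(x)).x$. By \eqref{eq:moser},
\[ \iota((b_t)_N)(\omega+m^*\sigma_t)=-m^*\dot\beta_t.\]
Since $d\dot\beta_t=\dot\sigma_t$, the pull-back of $\omega+m^*\sigma_t$ under this flow is independent of $t$. Finally, $F_N$ has the inverse $x\mapsto\psi(F^{-1}(m(x)))^{-1}.x$.
\end{proof}

\subsection{Iteration along the chain}
On $\cU^{(n)}$, put $\Phi^{(n)}=\log(e^{X_1}\cdots e^{X_n})$. A tuple $(X',X_n)$ is short if and only if
\[ X'\in\cU^{(n-1)}\quad\text{and}\quad(\Phi^{(n-1)}(X'),X_n)\in\cU.\]
On the products of orbits in $\cU^{(n)}$, define 2-forms by $\omega^{(1)}=\omega_{\cO_1}$ and
\[ \omega^{(n)}=\omega^{(n-1)}+\omega_{\cO_n}+(\Phi^{(n-1)},X_n)^*\sigma.\]
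By \eqref{eq:sigma}, the form $\omega^{(n)}+(\Phi^{(n)})^*\varpi$ is the 2-form of the fusion product $\cC_1\times\cdots\times\cC_n$.

\begin{proof}[Proof of Theorem \ref{th:lin}]
We construct equivariant diffeomorphisms $F^{(n)}\colon\cU_0^{(n)}\to\cU^{(n)}$, each given by a twist, such that
\begin{equation}\label{eq:ind}
\Phi^{(n)}\circ F^{(n)}=X_1+\cdots+X_n,\qquad (F^{(n)})^*\omega^{(n)}=\omega_{\cO_1}+\cdots+\omega_{\cO_n}.
\end{equation}
Let $F^{(1)}$ be the identity. By Propositions \ref{prop:twist}(a) and \ref{prop:short}(a), $(X,Y)\in\cU_0$ implies $X\in\fD$. Hence $F^{(n-1)}\times\on{id}$ is defined on $\cU_0^{(n)}$, and takes it onto
\[ \{(X',X_n)\in\cU^{(n-1)}\times\W|\ (\Phi^{(n-1)}(X'),X_n)\in\cU_0\}.\]
Let $G\times G$ act on $\cU^{(n-1)}\times\W$, with the first factor acting diagonally on $X'$. The twist by $\psi(\Phi^{(n-1)}(X'),X_n)$ maps the displayed set diffeomorphically onto $\cU^{(n)}$. Define $F^{(n)}$ as the composition of these two maps. Proposition \ref{prop:twist}, applied on each product of orbits, gives \eqref{eq:ind}.

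The last twist conjugates $X_1,\ldots,X_{n-1}$ by one and the same element. Hence it does not change the conjugacy classes of the first $n-1$ partial products, and (b) follows by induction. Take $\gamma=\exp\circ F^{(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sp}]
For $G=\Sp(2m,\R)$, take $z=J/2$. By Williamson's normal form, $\W$ consists of the matrices $JA$ with $A$ positive definite, and the eigenvalues of $h$ are the sums $d_i+d_j$. Thus $\fD$ is given by $\max d_i<\pi$, and no element of $D$ has the eigenvalue $-1$. Conversely, suppose a broken path first leaves $D$ at time $s_0>0$. By Lemmas \ref{lem:est} and \ref{lem:hyp}, $m_+$ tends to $2\pi$ as $s\to s_0$. Hence $-1$ is an eigenvalue at time $s_0$. The statement is therefore a special case of Theorem \ref{th:lin}.
\end{proof}

\subsection{Compact components}

\begin{proof}[Proof of Theorem \ref{th:compact}]
Let $R^s(\cC)$ be the set of short representations in $R(\cC)$.

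(a) By Theorem \ref{th:lin}, $\gamma$ restricts to an equivariant homeomorphism from
\[ \{X\in\cO_1\times\cdots\times\cO_n|\ \textstyle\sum X_i\in\cO_0\}\]
onto $R^s(\cC)$. The form $(\Phi^{(n)})^*\varpi$ vanishes on the level sets of $\Phi^{(n)}$. Hence the induced map is symplectic, by \eqref{eq:ind} and (iii).

(b) The action of $G$ on $R(\cC)$ is proper, since this space maps equivariantly to $\cC_0$, which has compact stabilizers. By Lemma \ref{lem:fam}, $R^s(\cC)$ is open and closed in $R(\cC)$. It therefore suffices to show that the fibers of the sum map $m\colon\cO_1\times\cdots\times\cO_n\to\W$ are compact and connected.

As in \cite{we:di}, consider the cross-section $N=m^{-1}(\fk)$. By Lemma \ref{lem:cone}(a), the product of orbits is $G\times_KN$. Since $G/K$ is contractible, $N$ is a connected manifold. It is symplectic, because its symplectic orthogonal is spanned by $\fp$, on which $\la m,[\cdot,\cdot]\ra$ is non-degenerate. Thus $N$ is a Hamiltonian $K$-manifold, and its moment map $N\to\fk$ is proper by Lemma \ref{lem:cone}(c). The fibers of a proper moment map on a connected manifold are connected \cite{le:no}. This shows also that $R^s(\cC)$ is connected.

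(c) The group $\Gamma$ acts through the pure braid group, so invariance follows from Proposition \ref{prop:short}(b). Up to orientation and free homotopy, every essential simple closed curve is the image of some $c_1\cdots c_j$ under a braid. A short representation therefore takes it to an element of $D$ or $D^{-1}$.

(d) The set $\cU^{(n)}$ is open and non-empty. For almost all $X$ in this set, $X_1$ and $X_2$ generate the semi-simple Lie algebra $\g$, and the powers of each $e^{X_i}$ are dense in a maximal compact torus containing $\exp(\R X_i)$. The closure of the image is then all of $G$.
\end{proof}

\section{Ergodicity}\label{sec:erg}

From now on $G$ is as in Theorem \ref{th:erg}, and $n\ge3$. Most of the argument takes place on the complex variety $\cR=G_\C^n$, and is common to both cases.

\subsection{Thimm actions}\label{subsec:thimm}
Let $r$ be the rank of $G_\C$, and let $b\colon\cR\to\C^{r(n+1)}$ list the fundamental characters of $g_1,\ldots,g_n$ and $g_1\cdots g_n$. For a regular class function $f$ on $G_\C$ and a loop $\ell$, put $f_\ell(\rho)=f(\rho(\ell))$. Let $\nabla f$ denote the gradient of $f$, translated to the Lie algebra. We use the following facts \cite{go:in,gu:gr,al:qu}.

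\begin{enumerate}
\item[(I)] The algebra $\C[\cR]^{G_\C}$ has a $\Gamma$-invariant Poisson bracket. It is given by a bivector field $\Pi$ on $\cR$, which is the sum of bivector fields $\Pi_i$ on the factors and of a constant linear combination of wedge products of generating vector fields for conjugation on different factors. In exponential coordinates at $1$, each $\Pi_i$ is the Kirillov structure plus terms of higher order.
\item[(II)] At points with central stabilizer and regular boundary values, $b$ is a submersion. For any real form, the bracket restricts there to that of the symplectic form on $M(\cC)$.
\item[(III)] Let $\ell=c_1\cdots c_j$. For $a$ in the centralizer of $\rho(\ell)$, let $a\bullet\rho$ be obtained by conjugating $g_1,\ldots,g_j$ by $a$. The Dehn twist along $\ell$ is $\rho\mapsto\rho(\ell)\bullet\rho$. Up to a sign convention, the Hamiltonian flow of $f_\ell$ is $\rho\mapsto\exp(s\nabla f(\rho(\ell)))\bullet\rho$.
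\end{enumerate}

Any essential simple closed curve can be brought into the form $c_1\cdots c_j$ by a braid. It is non-peripheral if $2\le j\le n-1$. Up to pure braids, there are only finitely many such curves.

Let $L\subset\C[\cR]^{G_\C}$ be the Lie algebra generated by the functions $f_\ell$, for all simple closed curves $\ell$, including the peripheral ones. It is invariant under the pure braid group.

\subsection{The additive limit}

\begin{proposition}\label{prop:rank}
At a generic point of $\cR$, the differentials of the functions in $L$ span a space of dimension $(n-1)\dim G$. That is, they span the conormal space to the orbit.
\end{proposition}

\begin{proof}
We scale all generators but the first. Substitute
\[ g_1=g,\qquad g_j=\exp(tX_j),\quad j\ge2.\]
A non-zero function $\phi\in L$ then has an expansion $t^k\phi^0(g,X)+O(t^{k+1})$, with a non-zero \emph{leading term} $\phi^0$. By (I), the bivector field becomes $t^{-1}\pi+O(1)$. Here $\pi$ is the Kirillov structure in the variables $X_2,\ldots,X_n$, with $g$ as a parameter. Hence the $\pi$-bracket of two leading terms is either zero or again a leading term. Furthermore, functions with algebraically independent leading terms have generically independent differentials, as one sees by letting $t\to0$. (This use of leading terms goes back to Ziglin \cite{zi:br}.)

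Restrict $g$ to a maximal torus $T_\C$. Let $\mathbb{F}$ be the field of rational functions on $T_\C\times\g_\C^{n-1}$ that are algebraic over the field generated by the leading terms. It is closed under the $\pi$-bracket, since derivations extend uniquely to algebraic extensions. It suffices to show that $\mathbb{F}$ has transcendence degree at least $(n-1)\dim G$.

Fix $j\ge3$, and write $Y=X_2$ and $Z=X_j$. The loops $c_1c_2$, $c_1c_j$ and $c_2c_j$ are simple. So are the images
\[ \ell_k=(c_1c_2)^k\,c_2\,(c_1c_2)^{-k}\,c_j\]
of $c_2c_j$ under the powers of a Dehn twist. Let $\kappa$ be a regular class function with $\kappa(e^X)=\frac12\la X,X\ra+O(|X|^3)$, for instance an affine function of the adjoint character. For non-constant $f$, the elements
\[ f_{c_1},\qquad f_{c_1c_2}-f_{c_1},\qquad f_{c_1c_j}-f_{c_1},\qquad \kappa_{\ell_k}-\kappa_{c_2}-\kappa_{c_j}\]
of $L$ have leading terms
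\[ f(g),\qquad \la\nabla f(g),Y\ra,\qquad \la\nabla f(g),Z\ra,\qquad \la\Ad_g^kY,Z\ra.\]
The first three show that $\mathbb{F}$ contains all functions of $g$, and the $\ft$-components of $Y$ and $Z$.

Choose root vectors with $\la e_\alpha,e_{-\alpha}\ra=1$, and put $Y_\alpha=\la Y,e_\alpha\ra$ and $Z_\alpha=\la Z,e_\alpha\ra$. Then
\[ \la\Ad_g^kY,Z\ra=\la Y_\ft,Z_\ft\ra+\sum_\alpha g^{-k\alpha}u_\alpha,\qquad u_\alpha=Y_\alpha Z_{-\alpha}.\]
The characters $g^\alpha$ are distinct. By the Vandermonde determinant, $u_\alpha\in\mathbb{F}$ for every root $\alpha$.

We now take brackets. Let $h_\alpha=[e_\alpha,e_{-\alpha}]$ and $y_\alpha=Y_\alpha Y_{-\alpha}$. Up to an overall sign,
\[ \{u_\alpha,u_{-\alpha}\}=\la Y,h_\alpha\ra\,\frac{u_\alpha u_{-\alpha}}{y_\alpha}-\la Z,h_\alpha\ra\,y_\alpha.\]
This is a non-trivial quadratic equation for $y_\alpha$ over $\mathbb{F}$, so $y_\alpha\in\mathbb{F}$. Similarly, suppose $\alpha+\beta$ is a root, and put $w_{\alpha\beta}=Y_{\alpha+\beta}/(Y_\alpha Y_\beta)$. With non-zero structure constants $N,N'$,
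\[ \{u_\alpha,u_\beta\}=N\,u_\alpha u_\beta\,w_{\alpha\beta}+N'\,\frac{u_{\alpha+\beta}}{w_{\alpha\beta}},\]
and hence $w_{\alpha\beta}\in\mathbb{F}$.

It remains to count. Take $r$ coordinates of $g$. Next, take the $\ft$-components of $Y$, the $y_\alpha$ for positive $\alpha$, and one $w_{\alpha\beta}$ with $\alpha,\beta>0$ for each non-simple positive root $\alpha+\beta$. These are $\dim G-r$ independent functions of $Y$. Finally, for each $j\ge3$ take the $\ft$-components of $Z$ and all the $u_\alpha$. For generic $Y$, these are linear coordinates on the $j$th factor. Altogether we have found $(n-1)\dim G$ independent elements of $\mathbb{F}$.
\end{proof}

\subsection{Invariant hypersurfaces}
The locus where the rank drops could a priori disconnect the real character variety. The following lemma rules this out for generic classes.

\begin{lemma}\label{lem:div}
Let $S\subset\cR$ be a proper Zariski closed subset, invariant under conjugation and under the pure braid group. If $S'$ is an irreducible component of $S$ of codimension one, then $b(S')$ is not Zariski dense.
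\end{lemma}

\begin{proof}
Since $G_\C$ is semi-simple and simply connected, $\C[\cR]$ is factorial and its units are constant \cite{po:pi}. Thus $S'$ is the zero set of an irreducible function $\phi$, unique up to a scalar. It is invariant under conjugation, because $G_\C$ is connected and has no characters.

Let $\vartheta$ be the Dehn twist along a simple closed curve $\ell$. It permutes the components of $S$, so $\phi\circ\vartheta^k=a\phi$ for some $k>0$ and some scalar $a$. The representations with $\rho(\ell)$ of finite order are Zariski dense, and are periodic points of $\vartheta$. Evaluating at one of them with $\phi(\rho)\ne0$, we see that $a$ is a root of unity. After enlarging $k$, we may assume $a=1$.

The representations for which $\rho(\ell)^k$ generates a Zariski dense subgroup of a maximal torus are also Zariski dense. For such $\rho$, the function $\phi$ is constant on the $\bullet$-orbit of that torus. By (III), it follows that $\{\phi,f_\ell\}=0$ for all $f$. Hence $\phi$ commutes with $L$.

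Let $U$ be a compact form of $G_\C$. By (II) and Proposition \ref{prop:rank}, $\phi$ is locally constant along the fibers of $b$, on a non-empty open subset of $U^n$. By analytic continuation, $d\phi$ is generically a linear combination of the components of $db$. Thus $\phi$ satisfies a polynomial equation $\sum_iQ_i(b)\phi^i=0$ of minimal degree, and $Q_0\ne0$ by minimality. The function $Q_0\circ b$ vanishes on $S'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:erg}}
Let $S\subset\cR$ be the Zariski closure of the set of points where either the stabilizer is larger than the center, or the differentials of $L$ fail to span the conormal space to the orbit. By Proposition \ref{prop:rank}, $S$ is a proper subset, and Lemma \ref{lem:div} applies to it.

For a non-peripheral curve $\ell=c_1\cdots c_j$, let $S_\ell$ be the set where $\rho(\ell)$ is not regular semi-simple, or where one of the tuples
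\[ (g_1,\ldots,g_j),\qquad (g_{j+1},\ldots,g_n,\ g_1\cdots g_n)\]
has an infinite centralizer. Each tuple has at least two independent entries, so $S_\ell$ is a proper closed subset. For the other non-peripheral curves, define $S_\ell$ by a change of generators.

A subvariety of codimension $k$ meets the generic fiber of $b$ in codimension at least $k$. Using Lemma \ref{lem:div}, and the finiteness of the set of curves modulo pure braids, we may choose $Q\neq0$ such that $Q(y)\ne0$ implies the following:
\begin{enumerate}
\item[(1)] $y$ is a regular value of $b$, and its $n+1$ classes are regular semi-simple.
\item[(2)] $S$ meets $b^{-1}(y)$ in codimension at least two.
\item[(3)] Each $S_\ell$ meets $b^{-1}(y)$ in codimension at least one.
\end{enumerate}

Let $\cC$ be a tuple of classes lying over such a point $y$. Put $R=R(\cC)$ in the compact case and $R=R^s(\cC)$ in the Hermitian case, and assume that $R$ is non-empty. By (1), $R$ is an open subset of $b^{-1}(y)\cap G^n$, and is a manifold whose real dimension is the complex dimension of $b^{-1}(y)$. It is connected. In the compact case this is the connectedness theorem for group-valued moment maps \cite{al:mo}, and in the Hermitian case it was shown in the proof of Theorem \ref{th:compact}.

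By (2), $R\cap S$ is a closed semi-algebraic subset of real codimension at least two. Hence
\[ M^\circ=(R\setminus S)/G\]
is a connected symplectic manifold, of full measure in $R/G$. By (3), each $R\cap S_\ell$ is a null set.

Let $u$ be a bounded measurable function on $R$, invariant under $G$ and under the pure braid group. We have to show that $u$ is almost everywhere constant.

Fix a non-peripheral simple closed curve $\ell$ and a maximal compact torus $T\subset G$. In the Hermitian case, orient $\ell$ so that $\rho(\ell)\in D$, as in Theorem \ref{th:compact}(c). Where $\rho(\ell)$ is regular, it is conjugate to a unique element $t_\ell(\rho)\in T$ whose logarithm lies in a fixed open alcove (compact case), or in the intersection of $\fD$ with a fixed open Weyl chamber of $K$ (Hermitian case). The conjugating element is unique modulo $T$. Hence the operations $\bullet$ define a smooth $T$-action on this open subset of $R$. It commutes with $G$ and preserves $t_\ell$, and the Dehn twist acts as $t_\ell(\rho)$.

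We claim that $t_\ell$ is a submersion on $R\setminus(S\cup S_\ell)$. Suppose that the $\bullet$-action of $\xi$ agrees at $\rho$ with infinitesimal conjugation by $\eta\in\g$. Then $\eta$ centralizes $g_{j+1},\ldots,g_n$ and $g_1\cdots g_n$, so $\eta=0$. It follows that $\xi$ centralizes $g_1,\ldots,g_j$, so $\xi=0$. Thus the Hamiltonian vector fields of the $f_\ell$ span an $r$-dimensional space on $M^\circ$ at this point, which proves the claim.

In particular, for every non-trivial character $\chi$ of $T$, one has $\chi(t_\ell)\ne1$ almost everywhere. Let $u_\chi$ be the corresponding Fourier component of $u$ for the $T$-action. Invariance under the Dehn twist gives
\[ (\chi(t_\ell)-1)\,u_\chi=0,\]
so $u_\chi=0$ almost everywhere. Therefore $u$ agrees almost everywhere with a $T$-invariant function. By (III), it is invariant under the Hamiltonian flow of $f_\ell$, for every $f$ that is real on $G$. Such functions span all regular class functions.

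Regard $u$ as a distribution on $M^\circ$. We have shown that it is annihilated by the Hamiltonian vector fields of the generators of $L$; for peripheral curves these vector fields are zero. Taking commutators, $u$ is annihilated by the Hamiltonian vector fields of all of $L$. By the definition of $S$, these span the complexified tangent space at every point of $M^\circ$. Hence $du=0$. Since $M^\circ$ is connected, $u$ is constant. \qed

\subsection{Special boundary classes}\label{subsec:special}
The hypothesis $Q(\cC)\ne0$ cannot simply be dropped. Take $G=\SU(3)$ and $n=3$, and let $\cC_3$ be central. Then $M(\cC)$ is a relative character variety of a sphere with three holes, and $\Gamma$ acts trivially on it. For suitable regular classes $\cC_0,\cC_1,\cC_2$, this variety has dimension two.

We do not know whether ergodicity holds whenever all boundary classes are regular. The proof of Proposition \ref{prop:rank} lets the classes vary, and gives no information on an individual fiber of $b$. By contrast, Theorems \ref{th:lin} and \ref{th:compact} hold for all orbits in $\fD$, singular or not.

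\end{document}
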